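\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\title{Integral canonical coordinates and variations of Hodge structure}
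\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Calabi--Yau differential equations are defined by integrality conditions, and they are expected to carry a variation of Hodge structure. We prove a statement of this kind in several variables. Let $M$ be a Calabi--Yau system in $h\geq2$ variables, with differential Galois group $\Sp_{2h+2}$, whose cubic form at the origin satisfies an explicit non-resonance condition. If its canonical coordinates and instanton numbers are $p$-integral for almost all $p$, then $M$ underlies a polarized real variation of Hodge structure. Moreover, its monodromy is cohomologically rigid and is defined over the ring of integers of a number field. Neither a geometric origin nor a strong Frobenius structure is assumed.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about what the integrality of canonical coordinates says about a differential equation. Let $L\in\Q(z)[z\frac{d}{dz}]$ be an irreducible self-dual operator of order $4$ with maximal unipotent monodromy (MUM) at zero. Its first two Frobenius solutions $y_0,y_1$ define the canonical coordinate $q=\exp(y_1/y_0)$. The Lambert expansion of its Yukawa coupling in $q$ defines the instanton numbers $n_d$. Following Almkvist and Zudilin \cite{AZ}, $L$ is called a \emph{Calabi--Yau operator} when $y_0$, $q$ and the $n_d$ are integral, a finite set of primes being allowed in the denominators. The model is the Picard--Fuchs operator of the mirror quintic, and several hundred candidates are listed in \cite{AESZ}.

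These conditions concern only the Taylor coefficients of a few series at one point. They are used because they are believed to detect operators that come from geometry, in agreement with the conjecture of Bombieri and Dwork. In particular, the following is expected.

\begin{conj}[see \cite{vS}]\label{conj}
The local system of a Calabi--Yau operator underlies a rational variation of Hodge structure with Hodge numbers $(1,1,1,1)$.
\end{conj}

Much is known in the opposite direction, from geometry or from a Frobenius structure to integrality \cite{KSV,Vol,BV,VM}. Conjecture~\ref{conj} is of a different nature, since it asks for archimedean information on the monodromy from $p$-adic information alone.

A family of Calabi--Yau threefolds with $h^{2,1}=h$ gives a system of rank $2h+2$ in $h$ variables, and the definition and the conjecture make sense for every $h$. We show that for $h\geq2$, under explicit genericity conditions, integrality does produce a variation of Hodge structure, with monodromy over a ring of algebraic integers.

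\subsection{Main result}

Let $z=(z_1,\dots,z_h)$, let $R$ be the local ring of $\Q[z]$ at the origin, and put $r=2h+2$.

\begin{defi}[Calabi--Yau system]\label{def_cy}
Let $M$ be a free $R$-module of rank $r$, with an integrable connection $\nabla$ having logarithmic poles along $z_1\cdots z_h=0$, a horizontal symplectic form $\pair{\,}{}$, and a filtration $M=F^0\supset F^1\supset F^2\supset F^3$ by direct summands. We call $M$ a \emph{Calabi--Yau system} if there are series $q_i=z_i(1+\cdots)\in\Q[[z]]$ and a basis $e_0,e_1,\dots,e_h,e^1,\dots,e^h,e^0$ of $M\otimes\Q[[z]]$ with the following properties.
\begin{enumerate}
\item The first $1$, $h+1$ and $2h+1$ vectors span $F^3$, $F^2$ and $F^1$. Up to antisymmetry, the only nonzero pairings are $\pair{e_0}{e^0}=\pair{e^i}{e_i}=1$ for $1\leq i\leq h$.
\item With $\partial_i=q_i\,\partial/\partial q_i$ and $\nabla_i=\nabla_{\partial_i}$, we have, for $1\leq i,j\leq h$,
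\begin{equation}\label{eq_normal}
\nabla_ie_0=e_i,\qquad \nabla_ie_j=\sum_{k=1}^hY_{ijk}e^k,\qquad \nabla_ie^j=\delta_{ij}e^0,\qquad\nabla_ie^0=0.
\end{equation}
\item The trilinear form $\kappa$ with coefficients $\kappa_{ijk}=Y_{ijk}(0)$ satisfies $\kappa(w,\cdot,\cdot)\neq0$ for all $w\neq0$.
\end{enumerate}
\end{defi}

This is the usual normal form at a MUM point \cite[Chapters 5 and 8]{CK}. We call the $q_i$ the \emph{canonical coordinates} and the basis the \emph{canonical basis}. If $e=y_0e_0$ generates $F^3$ over $R$, then $y_0$ and the $y_0\log q_i$ are solutions of the operators that annihilate $e$. Integrability and the symplectic form imply that $Y_{ijk}$ and $\partial_lY_{ijk}$ are symmetric in all their indices. Hence there are unique rational numbers $n_d$, the \emph{instanton numbers}, such that
\[
Y_{ijk}=\kappa_{ijk}+\sum_{d\in\Z_{\geq0}^h\setminus\{0\}}n_d\,d_id_jd_k\,\frac{q^d}{1-q^d}.
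\]
We say that $M$ is \emph{integral} if, for almost all primes $p$, every $q_i$ lies in $\Z_p[[z]]$ and every $n_d$ lies in $\Z_p$.

We write $\kappa(v)=\kappa(v,v,v)$, and we view $d\in\Z^h$ as the linear form $d(v)=\sum d_iv_i$.

\begin{defi}\label{def_res}
The form $\kappa$ is \emph{non-resonant} if, for every nonzero $d\in\Z_{\geq0}^h$, the form $d(v)$ does not divide $\kappa(v)$, and $d(v)^2$ is not equal to $\kappa(w,v,v)$ for any $w\in\C^h$.
\end{defi}

\begin{theo}\label{theo_main}
Let $M$ be an integral Calabi--Yau system in $h\geq2$ variables. Suppose that its differential Galois group is $\Sp_{2h+2}$ and that $\kappa$ is non-resonant. Then, on a dense Zariski open subset $U$ of $\C^h$:
\begin{enumerate}
\item $(M,\nabla,F,\pair{\,}{})$ underlies a polarized real variation of Hodge structure of weight $3$, with Hodge numbers $(1,h,h,1)$;
\item the monodromy representation $\pi_1(U)\to\Sp_{2h+2}(\C)$ is cohomologically rigid;
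\item this representation is conjugate to one with values in $\Sp_{2h+2}(\cO_K)$, where $\cO_K$ is the ring of integers of a number field.
\end{enumerate}
\end{theo}

Some remarks on the statement follow.

\textbullet\quad Cohomological rigidity means that $H^1(\overline U,j_{!*}\,\mathfrak{sp}(M))=0$ for a normal crossings compactification $j:U\to\overline U$, as in \cite{KP}. By (2), the geometric origin of $M$ would follow from Simpson's conjecture on rigid local systems \cite{Sim92}.

\textbullet\quad For $h\geq3$, non-resonance holds for every irreducible cubic with no polar quadric of rank one, so on a dense Zariski open set of cubics. For $h=2$, it holds when neither $\kappa$ nor its Hessian has a rational zero. An example is $2v_1^3+21v_1^2v_2+27v_1v_2^2+5v_2^3$, the intersection form of the complete intersection of degrees $(1,1),(1,1),(1,1),(1,2)$ in $\mathbb{P}^3\times\mathbb{P}^4$.

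\textbullet\quad Non-resonance always fails for $h=1$, so Conjecture~\ref{conj} itself remains open. It also fails for some interesting systems with $h\geq2$, such as the one attached to the bicubic in $\mathbb{P}^2\times\mathbb{P}^2$. We do not prove that one can take $K=\Q$.

\subsection{Strategy of the proof}

In Section~\ref{sec_frob} we turn integrality into a Frobenius structure $\varphi$ on power series at the origin. Nothing is known a priori about $\varphi$ elsewhere. The main $p$-adic step is Proposition~\ref{prop_reg}: on a general curve, $\varphi$ modulo $p^3$ is algebraic and has no poles. In Section~\ref{sec_stable} we deduce that the Higgs bundle $\gr_FM$ is stable. The theorem of Simpson and Mochizuki then gives a variation of Hodge structure $M'$ with the same Higgs bundle as $M$.

In one variable, $M$ and $M'$ could still differ by their accessory parameters. In Section~\ref{sec_rigid} we show that non-resonance leaves no such freedom, even infinitesimally. Section~\ref{sec_proof} concludes that $M'\simeq M$, and obtains rigidity from Hodge symmetry.

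\subsection{Previous results and comparison}

Kontsevich, Schwarz and Vologodsky \cite{KSV,Vol} related the integrality of instanton numbers to the Frobenius of crystalline cohomology. The matrix of Lemma~\ref{lemm_frob} is theirs. Beukers and Vlasenko \cite{BV} proved integrality of $q$ and of the $n_d$ from a suitable Frobenius structure over $\Z_p[[z]]$. Vargas-Montoya \cite{VM} gave a criterion for the $p$-integrality of $q$ under a weaker hypothesis of the same kind. His main tool is Christol's Frobenius antecedent \cite{Chr}, which we also use, but here integrality is the hypothesis.

As far as we know, Conjecture~\ref{conj} has been verified only for operators whose geometric origin is obtained by other means. This covers binomial sums (see \cite{vS}) and symplectically rigid operators \cite{BR}. Krishnamoorthy and Sheng \cite{KS} study the related question of whether connections that are periodic under Frobenius are motivic.

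The degree argument of Section~\ref{sec_stable} is modelled on the proof that periodic Higgs bundles are semistable \cite{LSZ}, although we do not have periodicity. Proposition~\ref{prop_unique} is a rigidity statement in the tradition of Fubini and Cartan; see \cite{Wang} for Legendrian surfaces. The passage from (2) to (3) is the theorem of Esnault and Groechenig \cite{EG}, in the form given by Klevdal and Patrikis \cite{KP}.

\section{Frobenius structure and Calabi--Yau systems}\label{sec_frob}

From now on $M$ is an integral Calabi--Yau system with differential Galois group $\Sp_r$. Non-resonance is not used before Section~\ref{sec_rigid}. Fix an $R$-basis of $M$, and let $M_p$ be its $\Z_p[[z]]$-span. For almost all $p$, the module $M_p$ is stable under the $\nabla_i$, and $\Z_p[[z]]=\Z_p[[q]]$.

\begin{lemm}\label{lemm_basis}
For almost all $p$, the canonical basis is a basis of $M_p$. The connection $M$ has regular singularities and quasi-unipotent local monodromy.
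\end{lemm}

\begin{proof}
Let $e=y_0e_0$ generate $F^3$ over $R$, with $y_0(0)=1$. Choose $v\in\Z^h$ with $\kappa(v)\neq0$, and put $\delta_v=\sum v_iz_i\,\partial/\partial z_i$ and $\omega_i=\delta_v\log q_i$. Then
\[
\pair{e}{\nabla_{\delta_v}^3e}=y_0^2\sum Y_{ijk}\,\omega_i\omega_j\omega_k .
\]
The left side is in $R$. For almost all $p$, the sum is a unit of $\Z_p[[z]]$. So $y_0^2$, and hence $y_0$, is a unit of $\Z_p[[z]]$. Thus $e_0$ and the $e_i$ lie in $M_p$. By condition (3), the $e^k$ can be solved for in \eqref{eq_normal} by inverting one minor that does not vanish at the origin. So they lie in $M_p$ for almost all $p$, and so does $e^0$. The determinant of the change of basis has a nonzero rational constant term, which gives the first assertion.

By \eqref{eq_normal}, $M_p/p$ is an iterated extension of trivial connections, so its $p$-curvature is nilpotent. The second assertion follows from Katz's theorem \cite[Theorem 13.0]{Katz}, applied on curves.
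\end{proof}

In particular, the monodromy group of $M$ and its subgroups of finite index are Zariski dense in $\Sp_r$.

\begin{lemm}\label{lemm_frob}
Let $\sigma_0$ be the endomorphism $q_i\mapsto q_i^p$ of $\Z_p[[q]]$. For almost all $p$, there is a $\sigma_0$-semilinear map $\varphi_0:M_p\to M_p$ such that
\[
\nabla_i\varphi_0=p\,\varphi_0\nabla_i,\qquad\pair{\varphi_0a}{\varphi_0b}=p^3\sigma_0\pair ab,\qquad\varphi_0(F^j)\subset p^jM_p .
\]
\end{lemm}

\begin{proof}
The series $\Delta=-\sum_dn_d\sum_{p\nmid m}q^{md}/m^3$ lies in $\Z_p[[q]]$ and satisfies $\partial_i\partial_j\partial_k\Delta=\sigma_0Y_{ijk}-Y_{ijk}$. Put
\begin{align*}
\varphi_0(e^0)&=e^0,& \varphi_0(e_j)&=p^2\Bigl(e_j+\sum_k(\partial_j\partial_k\Delta)e^k-(\partial_j\Delta)e^0\Bigr),\\
\varphi_0(e^j)&=p\,e^j,& \varphi_0(e_0)&=p^3\Bigl(e_0+\sum_k(\partial_k\Delta)e^k-2\Delta e^0\Bigr).
\end{align*}
The three properties follow by substitution from Definition~\ref{def_cy}.
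\end{proof}

We now choose a projective model. First modify $\mathbb{P}^h$ away from the origin so that the singular locus of $(M,\nabla,F,\pair{\,}{})$ lies in a simple normal crossings divisor, equal to $z_1\cdots z_h=0$ near the origin. The components through the origin have unipotent monodromy. Apply Kawamata's covering lemma \cite[Theorem 17]{Kaw} to the other components, with auxiliary divisors avoiding the origin, to make all local monodromies unipotent. Take Deligne's canonical extension \cite[II.5]{Del}. Finally, blow up away from the points above the origin until $F$ extends by subbundles.

We obtain a smooth projective variety $X$ over $\overline\Q$, generically finite over $\mathbb{P}^h$, a simple normal crossings divisor $D$, and a point $o\in X$ above the origin. The $z_i$ are local coordinates at $o$, and $D=\{z_1\cdots z_h=0\}$ near $o$. Our system extends to a filtered symplectic bundle on $X$, still written $M$, with a logarithmic connection whose residues are nilpotent. Put
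\[
E=\gr_FM=E^3\oplus E^2\oplus E^1\oplus E^0,\qquad\theta=\gr\nabla:E^j\to E^{j-1}\otimes\Omega^1_X(\log D).
\]
The rational Chern classes of $M$, and hence of $E$, vanish \cite[Appendix B]{EV}. Let $\widetilde X$ be the blow-up of $X$ at $o$ and $\widetilde D$ the inverse image of $D$. We pull everything back to $\widetilde X$ and fix a very ample line bundle on it.

\begin{theo}\label{theo_stable}
The logarithmic Higgs bundle $(E,\theta)$ on $\widetilde X$ is slope stable.
\end{theo}

\section{$p$-adic differential equations}\label{sec_padic}

Let $C\subset\widetilde X$ be a general complete intersection curve defined over $\overline\Q$. It is transversal to $\widetilde D$. It meets the exceptional divisor, and we let $t$ be a local parameter at one such point. Each $z_i$ is then $t$ times a unit.

Let $e$ be a local generator of $F^3$ on $C$, and write $\nabla$ for the derivative along a local generator of the logarithmic tangent sheaf. By the Lefschetz theorem, the monodromy on $C\setminus\widetilde D$ is Zariski dense in $\Sp_r$. So $M|_C$ and $\Sym^2M|_C$ are irreducible, and $e$ and $e^2$ are cyclic vectors. Therefore the two Wronskians
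\begin{equation}\label{eq_wr}
\bigwedge_{0\leq j<r}\nabla^je\qquad\text{and}\qquad\bigwedge_{0\leq j<r(r+1)/2}\nabla^j(e^2)
\end{equation}
are nonzero sections of line bundles on $C$. The same holds for $Y=\pair{e}{\nabla^3e}$, because $C$ is general.

All these data are defined over a number field. Let $p$ be a large prime that splits completely in it, and embed the field in $\Q_p$. The data then have good models over $\Z_p$. The three sections remain nonzero modulo $p$, and their orders of vanishing are bounded. Here and below, \emph{bounded} means bounded independently of $p$ and of the point considered.

Let $k$ be the function field of $C$ modulo $p$, and let $\widehat k=\F_p((t))\supset k$. Let $\cO$ be the $p$-adic completion of $\Z_p((t))$. Restriction to $C$ gives a homomorphism $\iota:\Z_p[[z]]\to\cO$ that sends each $q_i$ to a unit.

Fix any closed point $s$ of the special fibre of $C$. Let $B\subset\cO$ be the $p$-adic completion of the local ring of the model at $s$. Then $B\cap p\cO=pB$, and $\overline B=B/p$ is a discrete valuation ring with fraction field $k$. Let $\varpi$ be a uniformizer of $\overline B$ and $\ord$ its valuation. If $s\in\widetilde D$, let $x\in B$ be an equation of $\widetilde D$. Otherwise let $x$ be a lift of $1+\varpi$. Put $\delta=x\,d/dx$ and $\nabla=\nabla_\delta$.

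Since $x$ is a $p$-basis of both $\overline B$ and $\widehat k$, there is a unique Frobenius lift $\sigma$ of $\cO$ with $\sigma(x)=x^p$. It preserves $B$, and
\[
B=\bigoplus_{i=0}^{p-1}x^i\sigma(B),\qquad\cO=\bigoplus_{i=0}^{p-1}x^i\sigma(\cO),\qquad\delta\sigma=p\,\sigma\delta .
\]
We write $M_B\subset M_\cO$ for the modules of sections of $M$, and we put $\widetilde M=\sum_jp^{-j}F^jM_\cO$. Then $\widetilde M/p\widetilde M=E\otimes\widehat k$, and $p\nabla$ induces the Higgs field on it. Let $\theta_i$ be the endomorphism of $E\otimes\widehat k$ induced by $\nabla_i$.

\begin{lemm}\label{lemm_curve}
There is a $\sigma$-semilinear map $\varphi:\widetilde M\to M_\cO$, whose linearization is bijective, such that
\[
\nabla\varphi=\varphi\circ p\nabla\qquad\text{and}\qquad\pair{\varphi a}{\varphi b}=p^3\sigma\pair ab .
\]
The reduction $\Phi_s:\Fr^*E\otimes\widehat k\to M\otimes\widehat k$ of this linearization has the form $\Phi\circ\exp(\sum c_i\Fr^*\theta_i)$, where $c_i\in\widehat k$ and $\Phi$ does not depend on $s$.
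\end{lemm}

\begin{proof}
We use the usual Taylor formula for a change of Frobenius lift. Put $\lambda_i=\log(\sigma(\iota q_i)/\iota q_i^p)\in p\cO$. For $f\in\Z_p[[q]]$ we have $\sigma\iota(f)=\sum_\alpha\frac{\lambda^\alpha}{\alpha!}\iota\sigma_0(\partial^\alpha f)$, since both sides are ring homomorphisms that agree modulo $p$ and on the $p$-basis $q_i$. By Leibniz's rule,
\[
\varphi(f\otimes m)=\sigma(f)\sum_{\alpha\in\Z_{\geq0}^h}\frac{\lambda^\alpha}{\alpha!}\,\iota\varphi_0(\nabla^\alpha m)\qquad(f\in\cO,\ m\in M_p)
\]
is well defined and has the stated effect on the pairing. With $\omega_i=\delta\log\iota q_i$ we have $\delta\lambda_i=p\sigma(\omega_i)-p\omega_i$, which gives $\nabla\varphi=\varphi\circ p\nabla$.

As $p\geq5$, the element $\lambda^\alpha/\alpha!$ is divisible by $p^{\min(|\alpha|,4)}$. Since $\nabla^\alpha F^j\subset F^{j-|\alpha|}$, we get $\varphi(F^j)\subset p^jM_\cO$, and only the terms with $|\alpha|\leq j$ contribute to $p^{-j}\varphi$ modulo $p$. This gives the form of $\Phi_s$, with $c_i=\lambda_i/p$ and $\Phi$ induced by $\varphi_0$. The linearization is bijective because it identifies the perfect pairing $p^3\pair{\,}{}$ on $\widetilde M$ with that of $M_\cO$.
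\end{proof}

The aim of this section is the following result.

\begin{prop}\label{prop_reg}
If $p$ is large enough, then for every $s$ there is $\varepsilon\in\cO^\times$ with $\varepsilon^2\in B^\times$ such that
\[
\varepsilon\,\varphi(M_B)\subset M_B+p^3M_\cO .
\]
\end{prop}

Its proof needs two lemmas. The first constructs a Frobenius antecedent of $M_B$.

\begin{lemm}\label{lemm_ant}
Put $H=M_B\cap\varphi(\widetilde M)$ and $M_1=M_B\cap\varphi(M_\cO)$.
\begin{enumerate}
\item We have $M_B=\bigoplus_{i=0}^{p-1}x^iH$.
\item Let $B$ act on $M_1$ through $\sigma$. Then $M_1$ is free of rank $r$. It carries the connection $\nabla'=\nabla/p$ and the $B$-valued pairing $\pair{\,}{}'=\sigma^{-1}(p^{-3}\pair{\,}{})$. If $s\in\widetilde D$, the residue of $\nabla'$ is nilpotent.
\item The map $\varphi$ defines an $\cO$-linear isomorphism $g:M_\cO\to M_1\otimes_B\cO$ that respects the connections and the pairings.
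\end{enumerate}
\end{lemm}

\begin{proof}
(1) By Lemma~\ref{lemm_curve}, $M_\cO=\bigoplus_{i=0}^{p-1}x^i\varphi(\widetilde M)$. Since $(p\nabla)^4\widetilde M\subset p\widetilde M$, the operator $\nabla-i$ is topologically nilpotent on the $i$-th summand. The projectors are therefore $p$-adic limits of polynomials in $\nabla$ over $\Z_p$, and they preserve $M_B$. This proves (1) when $x$ is a unit. If $s\in\widetilde D$, then $\nabla-i$ is invertible on $M_B/x^iM_B$ for $0<i<p$, because the residue is nilpotent. So an element of $M_B$ in the $i$-th summand is divisible by $x^i$, and (1) follows again.

(2) and (3). Let $B$ act on $H$ through $\sigma$. By (1), $H$ is free of rank $r$, and $\varphi$ defines an $\cO$-linear isomorphism $g:\widetilde M\to H\otimes_B\cO$. After inverting $p$, it carries $\nabla$ to $\nabla'$ and $\pair{\,}{}$ to $\pair{\,}{}'$. We first show that, for $n\geq r-1$,
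\begin{equation}\label{eq_lattice}
M_\cO=\{v\in\widetilde M:\ \nabla^jv\in\widetilde M\text{ for }j\leq n\}.
\end{equation}
Suppose that $p^{-a}w$ belongs to the right side, with $a\geq1$ and $w\in M_\cO$. Since $\pair{e}{\widetilde M}\subset\cO$, we get $\pair{e}{\nabla^jw}\equiv0\bmod p$ for $j<r$. Hence $\pair{\nabla^je}{w}\equiv0\bmod p$ for $j<r$, and $w\in pM_\cO$ by \eqref{eq_wr}. This proves \eqref{eq_lattice}.

Put $H_n=\{y\in H:\nabla'^jy\in H\text{ for }j\leq n\}$. Then $H_{n+1}$ is the kernel of the $B$-linear map $\nabla':H_n\to H[1/p]/H_n$. As $\cO$ is flat over $B$, the formation of $H_n$ commutes with extension of scalars to $\cO$. By \eqref{eq_lattice}, for $n\geq r-1$ we have $H_n=M_1$ and $H_n\otimes\cO=g(M_\cO)$. This gives (3) and shows that $M_1$ is stable under $\nabla'$.

Moreover, $M_1=H[1/p]\cap g(M_\cO)$. So $M_1/pM_1$ embeds in a $\widehat k$-vector space and is free over $\overline B$. Thus $M_1$ is free over $B$. Its pairing takes values in $B[1/p]\cap\cO=B$.

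Finally, let $s\in\widetilde D$. By (1), $H/\sigma(x)H=M_B/xM_B$, on which $\nabla$ is nilpotent. So the residue of $\nabla'$ is nilpotent after inverting $p$. As $M_1$ is free, it is nilpotent.
\end{proof}

\begin{lemm}\label{lemm_pole}
Let $V$ be a free $\overline B$-module with a connection $\nabla$, whose residue is nilpotent if $s\in\widetilde D$. Let $v\in V\otimes k$ have order $n\in\Z$, and let $f\in k^\times$. If $2n\not\equiv\ord f\bmod p$, then $\nabla v-\frac{\delta f}{2f}v$ is nonzero and has order at most $n$.
\end{lemm}

\begin{proof}
Put $a=n-\frac12\ord f\in\F_p^\times$. If $s\notin\widetilde D$, the coefficient of $\varpi^{n-1}$ is $a$ times the leading coefficient of $v$. If $s\in\widetilde D$, the coefficient of $x^n$ is the image of that leading coefficient under $a+\mathrm{Res}$, which is invertible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_reg}]
The proof has three steps.

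\textbf{First step.} We find $w\in M_\cO$ and $\mu\in\widehat k^\times$ such that
\begin{equation}\label{eq_w}
g(w)\in M_1,\qquad w\equiv\mu e\bmod p,\qquad\pair ew\in p^3\cO,\qquad\mu^2\in k,
\end{equation}
and such that $\ord\mu^2$ is bounded above.

Let $\psi=\nabla^p-\nabla$ be the $p$-curvature of $M$ modulo $p$, and consider the symmetric form $Q(a,b)=\pair{a}{\psi^3b}$. On $\varphi(\widetilde M)$ modulo $p$ we have $\nabla^4=0$, so $\psi=-\nabla$. Let $v\in\widetilde M$ and put $w=p^3v$. Then $\pair ew\in p^3\cO$, and $w\equiv\mu e\bmod p$ for some $\mu\in\widehat k$. Since $\pair{e}{\nabla^je}=0$ for $j\leq2$, we have modulo $p$
\begin{equation}\label{eq_Q}
Q(\varphi v,\varphi v)=-\pair{\varphi v}{\varphi(p^3\nabla^3v)}=-\sigma\pair{w}{\nabla^3w}=-(\mu^2Y)^p .
\end{equation}
In particular $Q\neq0$. Now $Q$ is a global section of $\Sym^2M^\vee\otimes\Omega^1_C(\log\widetilde D)^{\otimes3p}$ on the special fibre, and the line subbundles of $\Sym^2M^\vee$ have degree bounded above. So the order of $Q$ at $s$ is at most $cp$, with $c$ bounded.

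By Lemma~\ref{lemm_ant}(1) and polarization, there is $y=\varphi(v)\in H$ with $\ord Q(y,y)\leq cp$. We take this $v$. Then $g(w)=p^3y\in M_1$. As $\widehat k/k$ is separable, \eqref{eq_Q} gives $\mu^2Y\in k^\times$ and $\ord\mu^2\leq c$.

\textbf{Second step.} We treat $g$ modulo $p$. Put $g_0=\mu g\bmod p$ and $\ell=\delta\mu/\mu=\delta(\mu^2)/2\mu^2$. The function $\ell\in k$ has at most a simple pole. By \eqref{eq_w}, $g_0(e)\in M_1/p$. Moreover,
\[
g_0(\nabla^je)=(\nabla'-\ell)^jg_0(e).
\]
The first Wronskian in \eqref{eq_wr} has bounded order. Hence $g_0$ lies in $\Hom(M_B,M_1)\otimes k$, and its order $n$ is bounded below. From $\pair{g_0a}{g_0b}'=\mu^2\pair ab$ we get $2n\leq\ord\mu^2$. So $n$ and $\ord\mu^2$ are both bounded.

The covariant derivative of $g_0$ is $\ell g_0$. By Lemma~\ref{lemm_pole}, $2n\equiv\ord\mu^2\bmod p$, and so $2n=\ord\mu^2$ for $p$ large. By Hensel's lemma, there is $u\in\cO^\times$ with $u\equiv\varpi^{-n}\mu\bmod p$ and $u^2\in B^\times$.

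We replace $g$, $\nabla'$, $\pair{\,}{}'$ and $w$ by $ug$, $\nabla'-\delta u/u$, $u^{-2}\pair{\,}{}'$ and $u^{-1}w$. The new connection and pairing are defined on $M_1$, and the new $g$ is a horizontal isometry. It is defined over $B$ modulo $p$. We still have $g(w)\in M_1$ and $\pair ew\in p^3\cO$, and now $w\equiv\varpi^ne\bmod p$.

\textbf{Third step.} Let $m\in\{1,2\}$ and suppose that $g$ is defined over $B$ modulo $p^m$. We prove the same modulo $p^{m+1}$.

Since the symplectic group is smooth, there is a $B$-linear isometric isomorphism $\gamma:M_B\to M_1$ congruent to $g$ modulo $p^m$. Write $\gamma^{-1}g=1+p^m\xi$. The reduction $\overline\xi$ lies in $\mathfrak{sp}(M)\otimes\widehat k$. Write $\gamma^{-1}\nabla'\gamma=\nabla+\eta$, with $\eta\in\End(M_B)$. The horizontality of $g$ reads
\[
\eta(1+p^m\xi)=-p^m[\nabla,\xi].
\]
So $\eta\in p^m\End(M_B)$, and the derivative $[\nabla,\overline\xi]$ lies in $\End(M_B/p)$.

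The vector $(1+p^m\xi)w=\gamma^{-1}g(w)$ lies in $M_B$. Pair it with $e$, and recall that $\pair ew\in p^3\cO$ and $m\leq2$. We obtain
\[
\varpi^n\pair{e}{\overline\xi e}\in\overline B .
\]
View $\overline\xi$ as the linear form $ab\mapsto\pair{a}{\overline\xi b}$ on $\Sym^2M\otimes\widehat k$. Its value on $e^2$ lies in $k$ and has a pole of bounded order, and its derivative is regular. By differentiation, its values on the $\nabla^j(e^2)$, for $j<r(r+1)/2$, lie in $k$ and have poles of bounded order. The second Wronskian in \eqref{eq_wr} now shows that $\overline\xi$ is defined over $k$, with a pole of bounded order.

As the derivative of $\overline\xi$ is regular, Lemma~\ref{lemm_pole} with $f=1$ shows that the order of a pole would be divisible by $p$. For $p$ large, $\overline\xi$ is therefore regular. So $g$ is defined over $B$ modulo $p^{m+1}$.

We conclude that the new $g$ is defined over $B$ modulo $p^3$. Since $M_1\subset M_B$ and $u$ acts through $\sigma$, the proposition holds with $\varepsilon=\sigma(u)$.
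\end{proof}

\section{Proof of Theorem~\ref{theo_stable}}\label{sec_stable}

Stability may be checked over $\overline\Q$. Suppose that $G\subset E$ is a saturated $\theta$-stable subsheaf of rank $a$, with $0<a<r$ and $\deg G\geq0$. At the generic point, $E^2\oplus E^1\oplus E^0$ is spanned by the images of the components of $\theta$. By Nakayama's lemma, any vector with a nonzero component in $E^3$ generates $E$ under $\theta$. Hence $G\subset E^2\oplus E^1\oplus E^0$.

Choose the curve $C$ so that $G$ is a subbundle along it, enlarge the number field so that $G$ is defined over it, and take $p$ as in Section~\ref{sec_padic}. We work on the special fibre of $C$.

The automorphism $\exp(\sum c_i\Fr^*\theta_i)$ preserves $\Fr^*G\otimes\widehat k$ and has determinant $1$ on it. By Lemma~\ref{lemm_curve}, the subspace
\[
\widehat S=\Phi_s(\Fr^*G\otimes\widehat k)\subset M\otimes\widehat k
\]
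and the isomorphism $\det\Phi_s:(\det G)^{\otimes p}\otimes\widehat k\to\det\widehat S$ do not depend on $s$. Since $\nabla\varphi=\varphi\circ p\nabla$ and $G$ is $\theta$-stable, $\widehat S$ is stable under $\nabla$.

For $j\leq2$, Proposition~\ref{prop_reg} gives
\[
\varepsilon\,\varphi(F^jM_B)\subset(M_B+p^3M_\cO)\cap p^jM_\cO=p^jM_B+p^3M_\cO .
\]
So the restriction of $\varepsilon\Phi_s$ to $\Fr^*(E^2\oplus E^1\oplus E^0)$ is defined over $k$ and regular at $s$. It follows that $\widehat S$ comes from a $\nabla$-stable subbundle $S$ of $M$ modulo $p$. As $\varepsilon^2$ is a unit at $s$, the square of $\det\Phi_s$ is defined over $k$ and regular at $s$. This holds for every $s$, so we obtain a nonzero morphism
\[
(\det G)^{\otimes2p}\longrightarrow(\det S)^{\otimes2}.
\]
Therefore $\deg S\geq p\deg G|_C\geq0$. On the other hand, the degrees of subbundles of $M$ modulo $p$ are bounded above.

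The $\nabla$-stable subsheaves of $M|_C$ of rank $a$, with degree in a fixed finite range, form a closed subscheme of a relative Quot scheme. This subscheme is of finite type over a localization of the ring of integers of our number field. We have shown that it has points in infinitely many characteristics, so it has a point in characteristic zero. This contradicts the irreducibility of $M|_C$.\hfill$\square$

\section{Some rigidity properties}\label{sec_rigid}

In this section the coefficients are complex and $\kappa$ is non-resonant. Let $A=A_0\oplus A_1\oplus A_2\oplus A_3$ be the span of the canonical basis, where the summands are spanned by $e_0$, the $e_i$, the $e^i$ and $e^0$. Thus $M\otimes\C[[q]]=A[[q]]$. Let $N_i$ be the constant term of the matrix of $\nabla_i$, and put $N_v=\sum v_iN_i$. By condition (3), $e_0$ generates $A$ under the $N_i$.

Let $\g=\mathfrak{sp}(A)=\bigoplus_j\g^j$, where $\g^j$ sends each $A_l$ to $A_{l-j}$. Then $N_i\in\g^{-1}$, and $F$ induces the filtration $\g^{\geq j}$ on $\g$. The next lemma is the only place where non-resonance is used.

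\begin{lemm}\label{lemm_res}
Let $d\in\Z_{\geq0}^h$ be nonzero and let $b\in\g$. If $d_ib+[N_i,b]\in\g^{\geq0}$ for all $i$, then $b\in\g^{\geq1}$.
\end{lemm}

\begin{proof}
The form $\beta(u,u')=\pair{bu}{u'}$ is symmetric. We have $b\in\g^{\geq j}$ if and only if $\beta(A_l,A_m)=0$ whenever $l+m<3+j$. So the hypothesis says that
\begin{equation}\label{eq_beta}
d(v)\beta(u,u')=\beta(N_vu,u')+\beta(u,N_vu')\qquad(u\in A_l,\ u'\in A_m,\ l+m\leq2).
\end{equation}
Consider the polynomials $\beta_{lm}(v)=\beta(N_v^le_0,N_v^me_0)$. They satisfy
\[
d\beta_{00}=2\beta_{10},\qquad d\beta_{10}=\beta_{20}+\beta_{11},\qquad d\beta_{11}=2\beta_{21},\qquad d\beta_{20}=\beta_{30}+\beta_{21}.
\]
By elimination,
\[
d^3\beta_{00}-6d\beta_{20}+4\beta_{30}=0 .
\]
Here $\beta_{30}=\beta(e^0,e_0)\kappa(v)$, and $\beta_{20}=\kappa(w,v,v)$ with $w_i=\beta(e^i,e_0)$. As $d$ does not divide $\kappa$, we get $\beta_{30}=0$. As $d^2$ is not a polar quadric, we then get $\beta_{00}=0$. Hence $w=0$ and $\beta_{10}=0$.

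Thus $\beta(A,e_0)=0$. Taking $u'=e_0$ in \eqref{eq_beta} gives $\beta(A_l,A_1)=0$ for $l\leq2$. So $\beta(A_l,A_m)=0$ whenever $l+m\leq3$.
\end{proof}

We also write $\nabla_i$ for the induced connection on $\g[[q]]$.

\begin{lemm}\label{lemm_step}
Let $a_1,\dots,a_h\in\g^{\geq0}[[q]]$ vanish to order at least $n\geq1$. Suppose that every $\nabla_ia_j-\nabla_ja_i$ vanishes to order at least $n+1$. Then there is a homogeneous $b\in\g^{\geq1}[q]$ of degree $n$ such that every $a_i-\nabla_ib$ vanishes to order at least $n+1$.
\end{lemm}

\begin{proof}
Let $|d|=n$, and let $a_{i,d}$ be the coefficient of $q^d$ in $a_i$. The operators $T_i=d_i+\ad N_i$ commute, and $T_ia_{j,d}=T_ja_{i,d}$. Choose $i$ with $d_i\neq0$. Then $T_i$ is invertible, and $b_d=T_i^{-1}a_{i,d}$ satisfies $T_jb_d=a_{j,d}$ for all $j$. By Lemma~\ref{lemm_res}, $b_d\in\g^{\geq1}$. We take $b=\sum b_dq^d$.
\end{proof}

The constant terms are handled by the next two lemmas.

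\begin{lemm}\label{lemm_limit}
Let $M'$ be the canonical extension to $X$ of a polarized real variation of Hodge structure of weight $3$ on $X\setminus D$ with unipotent local monodromy. Suppose that $\gr_FM'=(E,\theta)$, compatibly with the pairings.
\begin{enumerate}
\item The fibre $M'_o$ has a splitting of $F$, compatible with the pairing, that identifies it with $A$ and its residues with the $N_i$.
\item For $N=N_1+\dots+N_h$, the map $\ad N$ is injective on $\g^{\geq1}$.
\end{enumerate}
\end{lemm}

\begin{proof}
By \cite{Sch,CKS}, $M'_o$ carries a limit mixed Hodge structure whose weight filtration is the monodromy filtration of the sum of the residues. Its Deligne splitting $\bigoplus_{0\leq a,b\leq3}I^{a,b}$ is compatible with the pairing, and the residues have bidegree $(-1,-1)$. The line $F^3$ equals some $I^{3,b}$. A product of three residues is nonzero on it, so $b=3$. This line generates $M'_o$ under the residues, so $M'_o=\bigoplus I^{a,a}$. This proves (1).

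It also shows that $N:A_1\to A_2$ and $N^3:A_0\to A_3$ are bijective. Hence $N$ is the lowering operator of an $\mathfrak{sl}_2$-triple for which $\g^j$ has weight $2j$. This gives (2).
\end{proof}

\begin{lemm}\label{lemm_const}
Suppose that $\ad N$ is injective on $\g^{\geq1}$. Let $a_1,\dots,a_h\in\g^{\geq0}$ satisfy $[N_i,a_j]=[N_j,a_i]$ and $\sum a_i\in[N,\g]$. Then $a_i=[N_i,b]$ for some $b\in\g^{\geq1}$.
\end{lemm}

\begin{proof}
By homogeneity, $\sum a_i=[N,b]$ with $b\in\g^{\geq1}$. After subtracting $[N_i,b]$ from $a_i$, we may assume that $\sum a_i=0$. Then $[N,a_j]=0$, so $a_j\in\g^0$.

The operators $N_i+\epsilon a_i$ commute over $\C[\epsilon]/(\epsilon^2)$. Let $f$ be a homogeneous polynomial of degree $m$ that vanishes on $(N_i)$, and write its value on $(N_i+\epsilon a_i)$ as $\epsilon P$. The operator $P$ commutes with the $N_i$ and sends $A_l$ to $A_{l+m-1}$. Since $A$ is cyclic, $P$ is a homogeneous polynomial of degree $m-1$ in the $N_i$. So its symplectic adjoint is $(-1)^{m-1}P$. But the $N_i+\epsilon a_i$ are anti-self-adjoint, so this adjoint is also $(-1)^mP$. Hence $P=0$.

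It follows that $f(N_i)e_0\mapsto f(N_i+\epsilon a_i)e_0$, for all polynomials $f$, defines an automorphism $1-\epsilon b$ of $A[\epsilon]$. Here $b$ sends $A_l$ to $A_{l-1}$, and $a_i=[N_i,b]$. The anti-self-adjoint part of $b$ satisfies the same equations and lies in $\g^1$.
\end{proof}

\begin{prop}\label{prop_unique}
Let $M'$ be as in Lemma~\ref{lemm_limit}. Then $M'$ and $M$ are isomorphic on $X\setminus D$ as filtered symplectic flat bundles.
\end{prop}

\begin{proof}
Lift the splitting of Lemma~\ref{lemm_limit} to a splitting over $\C[[q]]$ compatible with the pairing. This identifies the completion of $M'$ at $o$ with $A[[q]]$. Its connection becomes $\nabla_i+a_i$, with $a_i\in\g^{\geq0}[[q]]$ and $a_i(0)=0$.

Integrability gives $\nabla_ia_j-\nabla_ja_i=-[a_i,a_j]$. So Lemma~\ref{lemm_step} applies whenever the $a_i$ vanish to order $n\geq1$. Conjugation by $\exp(b)$ then gives a connection of the same form in which the $a_i$ vanish to order $n+1$. In the limit we obtain a formal isomorphism $\Psi:M'\to M$ that is horizontal, symplectic and filtered, and induces the identity on $E$. It converges near $o$, being a horizontal section of a logarithmic connection with nilpotent residues.

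Continue $\Psi$ to the universal cover of $X\setminus D$. By analytic continuation, it keeps all these properties. If $\gamma$ is a deck transformation, then $(\gamma^*\Psi)\Psi^{-1}$ is a horizontal automorphism of $M$ that is the identity on $F^3$. The derivatives of $F^3$ span $M$ on an open set, so this automorphism is the identity. Hence $\Psi$ descends to $X\setminus D$.
\end{proof}

\section{Proof of Theorem~\ref{theo_main}}\label{sec_proof}

(1). We use the Kobayashi--Hitchin correspondence of Simpson and Mochizuki \cite{Sim88}, \cite[Theorem 1.4]{Moc}. It states that a stable logarithmic Higgs bundle with vanishing rational Chern classes, given the trivial parabolic structure, has an adapted pluriharmonic metric, unique up to a positive constant. By Theorem~\ref{theo_stable}, it applies to $(E,\theta)$ on $(\widetilde X,\widetilde D)$.

For $|\lambda|=1$, multiplication by $\lambda^{-j}$ on $E^j$ identifies $(E,\theta)$ with $(E,\lambda\theta)$, which has the same pluriharmonic metrics. By uniqueness, the $E^j$ are orthogonal. Likewise, the pairing identifies $(E,\theta)$ with its dual, and this is an isometry once the metric is rescaled. So the associated flat bundle $M'$ on $X\setminus D$ is a polarized complex variation of Hodge structure, and the symplectic form is flat.

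Let $P$ be the flat Hermitian form equal to $(-1)^{3-j}$ times the metric on $E^j$. Define a flat antilinear map $J$ by $P(u,v)=i\pair{u}{Jv}$. In an orthonormal symplectic frame adapted to the $E^j$, one checks that $J^2=1$, that $J$ exchanges $E^j$ and $E^{3-j}$, and that $\pair{Ju}{Jv}=\overline{\pair uv}$. Thus $M'$ is a polarized real variation of weight $3$.

The parabolic structure is trivial and the residues of $\theta$ are nilpotent. By the local description of tame harmonic bundles \cite{Sim90} and the norm estimates of \cite{Sch}, $M'$ has unipotent local monodromy, and the graded bundle of its canonical extension agrees with $E$ at the general points of $D$. Both bundles are locally free, so they agree on $X$. Proposition~\ref{prop_unique} now gives $M\simeq M'$ on $X\setminus D$.

It remains to descend $J$. Let $U\subset\C^h$ be a dense Zariski open set on which the data of $M$ are nonsingular, and over which $X\setminus D$ is finite \'etale. The sheets of the cover give flat real structures on $M$ over the universal cover of $U$. The product of any two of them is symplectic and commutes with a subgroup of finite index of the monodromy group. So it equals $\pm1$. The sign is $+$, because $i\pair{e}{Je}>0$ on $F^3$ for each of them. Hence they all coincide, and $J$ descends to $U$.

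\smallskip
(2). Put $\fs=\mathfrak{sp}(M)$, a polarized real variation of weight $0$. We use the following facts from \cite{Sai}. The group $H^1(X\setminus D,\fs)$ has a functorial real mixed Hodge structure. Its subspace $F^1$ is the image of the first hypercohomology group on $X$ of the complex
\[
F^1\fs\longrightarrow F^0\fs\otimes\Omega_X^1(\log D)\longrightarrow F^{-1}\fs\otimes\Omega_X^2(\log D)\longrightarrow\cdots.
\]
Its lowest weight part $W_1$ is pure of weight $1$, and equals $H^1(j_{!*}\fs)$ for any normal crossings compactification. In particular, a class in $W_1$ vanishes on a small loop around each component of $\widetilde D$.

The group $W_1H^1(U,\fs)$ injects into $W_1$ of the cover of $U$, and $W_1$ does not change when a divisor is removed. So it is enough to show that $W_1=0$ on $X\setminus D$. In a pure real Hodge structure of weight $1$ we have $W_1=F^1W_1\oplus\overline{F^1W_1}$. We therefore take $\eta\in F^1W_1$ and prove that $\eta=0$.

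Represent $\eta$, on an analytic open cover of $X$, by closed forms $a_\alpha$ in $F^0\fs\otimes\Omega^1_X(\log D)$ and a cocycle $b_{\alpha\beta}$ in $F^1\fs$, with $a_\alpha-a_\beta=\nabla b_{\alpha\beta}$. On a chart containing $o$, write the form as $a=\sum a_i\,dq_i/q_i$, with $a_i\in\g^{\geq0}[[q]]$. Closedness gives $[N_i,a_j(0)]=[N_j,a_i(0)]$. The restriction of $\eta$ to a loop around the exceptional divisor is the class of $\sum a_i(0)$ in $\g/[N,\g]$, and it vanishes.

By part (1), Lemma~\ref{lemm_limit} applies to $M$. So Lemma~\ref{lemm_const} removes the constant terms of the $a_i$, and Lemma~\ref{lemm_step} removes the others, degree by degree. We obtain $b\in\g^{\geq1}[[q]]$ with $\nabla b=a$. This series converges, since $(b,1)$ is a horizontal section of a logarithmic connection on $\fs\oplus\cO_X$ with nilpotent residues.

On the universal cover of $X\setminus D$, the class $\eta$ vanishes. So there are sections $b_\alpha$ of $\fs$ on the inverse images of the charts, with $\nabla b_\alpha=a_\alpha$ and $b_\alpha-b_\beta=b_{\alpha\beta}$. After adding a flat section, we may assume that one of them equals $b$ on a nonempty open set. The $b_\alpha$ glue to a holomorphic section of $\fs/F^1\fs$ that vanishes on this set, and hence everywhere.

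For each deck transformation $\gamma$, the differences $\gamma^*b_\alpha-b_\alpha$ therefore glue to a flat section that lies in $F^1\fs$ at every point. Such flat sections form a proper subrepresentation of $\fs$. It is zero, because the monodromy is Zariski dense and $\mathfrak{sp}_r$ is simple. So the $b_\alpha$ descend, and $\eta=0$.

\smallskip
(3). Theorem~1.2 of \cite{KP} concerns a representation of the fundamental group of a smooth quasi-projective variety in a split reductive group $G$. If it is $G$-irreducible and cohomologically rigid, with quasi-unipotent local monodromy and finite abelianization, then it is conjugate to a representation in $G(\cO_K)$ for some number field $K$. For $G=\Sp_r$, these conditions hold by Zariski density, by part (2) and by Lemma~\ref{lemm_basis}.\hfill$\square$

\end{document}
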